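\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}
\newtheorem{defi}[prop]{Definition}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ddbar}{\sqrt{-1}\partial\bar\partial}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}
\title[Ricci iteration on Fano manifolds]{Ricci iteration on Fano manifolds without K\"ahler-Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Ricci iteration $\Ric(\omega_k)=\omega_{k-1}$ on a Fano manifold $X$ satisfies the conclusion of the Hamilton-Tian conjecture if and only if $X$ is K-semistable. In that case it converges to the K\"ahler-Einstein metric on the K-polystable degeneration of $X$. On a $\mathbf G$-spherical Fano manifold, with no stability assumption, we prove Perelman-type estimates for the invariant iteration and show that every limit is an equivariant $\mathbb C^*$-degeneration of $X$. As an application, every toric or horospherical Fano manifold carries a K\"ahler metric whose Ricci form is its pull-back by an automorphism.
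\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a Fano manifold $X$ of dimension $n$ and a K\"ahler form $\omega_0\in 2\pi c_1(X)$. By Yau's theorem \cite{Ya} there is a unique sequence of K\"ahler forms $\omega_k\in 2\pi c_1(X)$ with
\begin{align}\label{iteration}
\Ric(\omega_k)=\omega_{k-1},\qquad k\ge 1.
\end{align}
This is the Ricci iteration. It goes back to Nadel \cite{Na} and was developed by Rubinstein \cite{Ru} and Keller \cite{Ke}. It is the backward Euler scheme, with time step one, for the normalized K\"ahler-Ricci (KR) flow $\partial_t\omega=-\Ric(\omega)+\omega$. Along the flow, Perelman bounded the diameter and the Ricci potential (see \cite{ST}). The limit of the flow is described by the Hamilton-Tian (HT) conjecture \cite{Ti97}, which is now a theorem \cite{TZh,CW,Bam}. The corresponding problem for (\ref{iteration}) is the following.

\smallskip
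{\it Does every subsequence of $(X,\omega_k)$ have a further subsequence which converges to a (singular) KR soliton on a $\mathbb Q$-Fano variety, in the Gromov-Hausdorff sense and smoothly on the regular part?}
\smallskip

The answer is known when $X$ admits a K\"ahler-Einstein (KE) metric. Rubinstein conjectured convergence in this case and proved it under an assumption on the $\alpha$-invariant \cite{Ru}. Berman-Boucksom-Eyssidieux-Guedj-Zeriahi treated manifolds with proper K-energy \cite{BBEGZ}, and Darvas-Rubinstein proved convergence modulo automorphisms on every KE Fano manifold \cite{DR}. K. Zhang extended this to the iteration for constant scalar curvature metrics \cite{Zh}. All of these results assume that the canonical metric exists on $X$. Without this assumption we know of no earlier convergence result, or even diameter bound, for (\ref{iteration}).

Much more is known for the flow. Chen-Sun-Wang described its limit by algebraic degenerations \cite{CSW}, and finer asymptotics in the K-semistable case are studied in \cite{asym}. On a $\mathbf G$-spherical Fano manifold, Wang-Zhu showed that the limit is reached by a single torus $\mathbb C^*$-degeneration \cite{WZ}.

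In this paper we answer the above question for every Fano manifold, and we use the idea of Wang-Zhu to control the whole iteration on spherical ones. Let $h_k$ be the Ricci potential of $\omega_k$, normalized by $\int_X(e^{h_k}-1)\omega_k^n=0$. By a {\it $\mathbb Q$-Fano limit} of (\ref{iteration}) we mean a $\mathbb Q$-Fano variety $W$ with a positive current $\omega\in 2\pi c_1(W)$ such that
\begin{itemize}
\item $\omega$ has continuous potentials and is a smooth K\"ahler form on $W_{\reg}$;
\item the metric completion of $(W_{\reg},\omega)$ is homeomorphic to $W$;
\item a subsequence of $(X,\omega_k)$ converges to this completion in the Gromov-Hausdorff sense, and smoothly on $W_{\reg}$.
\end{itemize}
It is a KR soliton if its Ricci potential has holomorphic gradient on $W_{\reg}$.

\begin{thm}\label{main}
Let $X$ be a Fano manifold and let $\omega_0\in 2\pi c_1(X)$ be any K\"ahler form.
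\begin{enumerate}
\item For every $\epsilon>0$ there is a set $S\subset\mathbb N$ of lower density at least $1-\epsilon$ on which $\diam(X,\omega_k)+\|h_k\|_{C^0}$ is bounded. Every sequence $k_i\to\infty$ in $S$ has a subsequence converging to a $\mathbb Q$-Fano limit.
\item If $X$ is K-semistable, then $\|h_k\|_{C^0}\to0$, and the whole sequence $(X,\omega_k)$ converges to the KE metric on the K-polystable degeneration of $X$.
\item If $X$ is K-unstable, then some $\mathbb Q$-Fano limit is not a KR soliton.
\end{enumerate}
Thus the HT problem for (\ref{iteration}) has a positive answer if and only if $X$ is K-semistable.
\end{thm}

Part (3) applies even when $X$ itself admits a KR soliton. For spherical manifolds we remove the exceptional indices in part (1) and identify the limit varieties.

\begin{thm}\label{spherical}
Let $\mathbf G$ be a connected complex reductive group with maximal compact subgroup $\mathbf K$, and let $X$ be a $\mathbf G$-spherical Fano manifold. There is a constant $C$ such that for every $\mathbf K$-invariant $\omega_0$,
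$$\limsup_{k\to\infty}\big(\diam(X,\omega_k)+\|h_k\|_{C^0}\big)\le C.$$
Every Gromov-Hausdorff limit of $(X,\omega_k)$ is a $\mathbb Q$-Fano limit. Its underlying variety is $\mathbf G$-spherical, and is the central fiber of the $\mathbf G$-equivariant $\mathbb C^*$-degeneration of $X$ given by an element of the valuation cone. Only finitely many varieties occur.
\end{thm}

On horospherical manifolds, which include toric manifolds and homogeneous toric bundles, we obtain metrics that play the role of solitons for the iteration.

\begin{cor}\label{selfsimilar}
Let $X$ be a $\mathbf G$-horospherical Fano manifold.
\begin{enumerate}
\item If $\omega_0$ is $\mathbf K$-invariant, there are $g_k\in{\rm Aut}(X)$ such that $\{g_k^*\omega_k\}$ is relatively compact in the space of smooth K\"ahler forms.
\item There are a $\mathbf K$-invariant K\"ahler form $\omega\in2\pi c_1(X)$ and $g\in{\rm Aut}^0(X)$ with
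\begin{align}\label{ss}
\Ric(\omega)=g^*\omega.
\end{align}
Such an $\omega$ is not a KR soliton unless it is KE.
\item On the blow-up of $\mathbb CP^n$ at a point, $n\ge2$, all $U(n)$-invariant iterations converge smoothly, modulo automorphisms, to the same solution of (\ref{ss}).
\end{enumerate}
\end{cor}

Part (2) is a discrete counterpart of the existence of KR solitons on toric Fano manifolds \cite{WaZ}.

\begin{rem}
Two finer questions remain open. We do not know whether one can take $S=\mathbb N$ in Theorem \ref{main}(1) on every K-unstable manifold. We also do not know whether the iteration converges to a solution of (\ref{ss}) on every horospherical manifold.
\end{rem}

We now sketch the proofs. The main difficulty is that no analogue of Perelman's entropy is known for (\ref{iteration}). We work instead with the amount $d_k$ by which the Ding functional drops at step $k$. We show that the diameter is at most linear in $d_k$, while $\sup h_k$ is at most logarithmic in $d_k$. Tian's $\alpha$-invariant then bounds the averages of $d_k$, and the partial $C^0$-estimate of Liu-Sz\'ekelyhidi \cite{LS} produces limits. Part (3) of Theorem \ref{main} comes from a rigidity statement: two consecutive terms of an iteration cannot both be solitons unless they are KE.

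To bound every $d_k$, one would like to restart the $\alpha$-invariant argument at late times. The constant in that argument may deteriorate as the metrics degenerate. Here we use the key observation of \cite[Section 6]{WZ}. On a spherical manifold the spaces of sections are multiplicity free, so the Kodaira embeddings of invariant metrics differ by elements of one torus. In \cite[Section 4]{WZ} the weights of a normal degeneration are shown to be affine in the highest weight. We prove a metric version of this fact. It yields a Harnack inequality whose leading constant depends only on the moment polytope (Proposition \ref{harnack}).

Section 2 contains the estimates in terms of $d_k$. In Section 3 we construct the limits and prove Theorem \ref{main}. Section 4 treats invariant metrics on spherical manifolds. Theorem \ref{spherical} is proved in Section 5, and Corollary \ref{selfsimilar} in Section 6.

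\section{Energy estimates for the Ricci iteration}

We write a positively curved Hermitian metric on $K_X^{-1}$ as $e^{-\phi}$ and also regard it as a volume form. The letters $\phi,\psi$ denote such metrics, {\it normalized} by $\int_Xe^{-\phi}=1$. Put
$$\omega_\phi=\ddbar\phi,\qquad V=\int_X\omega_\phi^n,\qquad \MA(\phi)=\frac{\omega_\phi^n}{V},\qquad h_\phi=\log\frac{e^{-\phi}}{\MA(\phi)}.$$
Then $\Ric(\omega_\phi)=\omega_\phi+\ddbar h_\phi$. If $\omega_k=\omega_{\phi_k}$, then (\ref{iteration}) becomes
\begin{align}\label{potential}
\MA(\phi_k)=e^{-\phi_{k-1}},\qquad h_k=\phi_{k-1}-\phi_k.
\end{align}
We fix a reference metric $\phi_*$. Constants $C_n$ depend only on $n$.

\begin{lem}\label{basic}
Suppose that $\Ric(\omega_\phi)\ge0$. Write $\mu=\MA(\phi)$, $h=h_\phi$ and $D=\diam(X,\omega_\phi)$. Then
\begin{enumerate}
\item $D\le C_n\big(1-\int_Xh\,d\mu\big)$;
\item $\sup h\le 2n\log(1+D)+C_n$;
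\item $\sup u\le\int_Xu\,d\mu+C_nD^2$ for every $\omega_\phi$-plurisubharmonic function $u$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The probability measure $e^h\mu$ satisfies the Poincar\'e inequality ${\rm Var}(f)\le\int|\nabla f|^2e^hd\mu$ \cite{Fu}. By Gromov-Milman \cite{GM}, this implies
$$\int_Xe^{c|f-m|}e^h\,d\mu\le C$$
for every $1$-Lipschitz function $f$ with $e^h\mu$-mean $m$, where $c,C>0$ are universal. Jensen's inequality gives
$$c\int_X|f-m|\,d\mu\le\log C-\int_Xh\,d\mu.$$
Take points $x,y$ at distance $D$ and let $f={\rm dist}(x,\cdot)$. At one of these points $|f-m|\ge D/2$. So $|f-m|\ge D/4$ on a ball of radius $D/4$, which has $\mu$-measure at least $4^{-2n}$ by Bishop-Gromov. Since $\int h\,d\mu\le0$, this proves (1).

(2) The scalar curvature is nonnegative, so $\Delta h\ge-n$ and $\Delta e^h\ge-ne^h$. The Li-Yau upper bound for the heat kernel at time one \cite{LY} gives
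$$e^{h(x)}\le\frac{C_n}{\mu(B(x,1))}\int_Xe^hd\mu\le C_n(1+D)^{2n}.$$

(3) This follows from $\Delta u\ge-n$ and the lower bound $-C_nD^2/V$ for the Green function \cite{BM}.
\end{proof}

The Monge-Amp\`ere energy $E$ is defined, up to a constant, by
$$E(\psi)-E(\phi)=\frac1{n+1}\sum_{j=0}^nI_j,\qquad I_j=\frac1V\int_X(\psi-\phi)\,\omega_\psi^j\wedge\omega_\phi^{n-j}.$$
On normalized metrics the Ding functional equals $-E$. Set
$$d_k=E(\phi_k)-E(\phi_{k-1}).$$
The inequality $d_k\ge0$ is the known monotonicity of the iteration \cite{Ru}.

\begin{lem}\label{step}
For $k\ge1$ we have
\begin{gather}
0\le-\int_Xh_k\MA(\phi_k)\le d_k,\label{entropy}\\
\diam(X,\omega_k)\le C_n(1+d_k),\qquad \sup h_k\le C_n\log(2+d_k).\label{upper}
\end{gather}
For $k\ge2$ we also have
\begin{align}\label{lower}
-\inf h_k\le(n+1)d_k+C_n(1+d_{k-1})^2.
\end{align}
\end{lem}

\begin{proof}
Take $\psi=\phi_k$ and $\phi=\phi_{k-1}$, so that $\psi-\phi=-h_k$. Integration by parts gives $I_0\ge I_1\ge\dots\ge I_n$, and Jensen's inequality gives $I_n\ge0$. This proves (\ref{entropy}) and shows that $I_0\le(n+1)d_k$. Now (\ref{upper}) follows from Lemma \ref{basic}(1),(2). The function $-h_k$ is $\omega_{k-1}$-plurisubharmonic, with mean $I_0$ with respect to $\MA(\phi_{k-1})$. Hence (\ref{lower}) follows from Lemma \ref{basic}(3).
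\end{proof}

By (\ref{upper}), for each $\gamma>0$ there is $B(\gamma)>0$, depending only on $\gamma$ and $n$, such that
\begin{align}\label{absorb}
\gamma\sup h_k\le\tfrac12d_k+B(\gamma).
\end{align}

\begin{prop}\label{mean}
There are constants $B_0=B_0(X)$ and $C=C(X,\omega_0)$ such that
$$\sum_{k=1}^Nd_k\le2B_0N+C\quad\text{for all }N.$$
\end{prop}

\begin{proof}
By \cite{Ti87} there are $\alpha\in(0,1)$ and $C$ such that $\int e^{-\alpha(u-\sup u)}e^{-\phi_*}\le C$ for all $\omega_{\phi_*}$-plurisubharmonic $u$. For $u=\phi_N-\phi_*$ we get
$$1=\int_Xe^{-u}e^{-\phi_*}\le Ce^{(1-\alpha)\sup(-u)-\alpha\sup u}.$$
With $\gamma_0=(1-\alpha)/\alpha$, it follows that
$$\sum_{k=1}^Nd_k\le\sup(\phi_N-\phi_0)\le\gamma_0\sup(\phi_0-\phi_N)+C\le\gamma_0\sum_{k=1}^N\sup h_k+C.$$
Now apply (\ref{absorb}) and put $B_0=B(\gamma_0)$.
\end{proof}

\begin{defi}
A sequence $k_i\to\infty$ is tame if $\limsup_{i\to\infty}d_{k_i-j}<\infty$ for every $j\ge0$.
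\end{defi}

\begin{cor}\label{density}
For every $\epsilon>0$ there is a set $S\subset\mathbb N$ of lower density at least $1-\epsilon$ whose increasing enumeration is tame.
\end{cor}

\begin{proof}
Let $S$ be the set of $k$ such that $d_{k-j}\le M(1+j)^2$ for all $0\le j<k$. By Proposition \ref{mean}, $\sum_{k\le N}d_k\le CN$. So at most $\sum_{j\ge0}CNM^{-1}(1+j)^{-2}$ integers $k\le N$ lie outside $S$. Take $M$ large.
\end{proof}

\section{$\mathbb Q$-Fano limits of the Ricci iteration}

\subsection{Kodaira embeddings}

Let $R_m=H^0(X,K_X^{-m})$. For $\sigma\in R_m$ put $|\sigma|^2_\phi=|\sigma|^2e^{-m\phi}$. We take $L^2$-norms with respect to $\MA(\phi)$. If $\Ric(\omega_\phi)\ge0$, the Bochner formula and the maximum principle give the standard estimate
\begin{align}\label{gradient}
\sup|\nabla\sigma|_\phi\le C_n\sqrt m\,\sup|\sigma|_\phi.
\end{align}
We use the following theorem of Liu-Sz\'ekelyhidi \cite{LS}, which extends the work of Donaldson-Sun \cite{DS}.

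\begin{thm}\label{LS}
Given $X$ and $D$, there are $l$ and $C$ with the following properties. If $\Ric(\omega_\phi)\ge0$ and $\diam(X,\omega_\phi)\le D$, then an $L^2$-orthonormal basis $\{s_a\}$ of $R_l$ defines an embedding $\Phi$ of $X$ into projective space, and
$$\Big|\log\sum_a|s_a|_\phi^2\Big|\le C.$$
Any sequence of such metrics has a subsequence along which the metric spaces converge to a space $Z$, the images $\Phi_i(X)$ converge to a normal variety $W$, and the maps $\Phi_i$ converge to a homeomorphism $Z\to W$.
\end{thm}

Since $W$ is normal, the convergence of $\Phi_i(X)$ as cycles is also convergence in the Hilbert scheme \cite[III.9.11]{Har}.

\begin{prop}\label{limit}
Let $k_i$ be tame. After passing to a subsequence, the following holds. The limit $W$ of the embeddings $\Phi_i$ associated to $\phi_{k_i}$ is a $\mathbb Q$-Fano variety. There are continuous normalized metrics $\phi,\phi^-$ on $K_W^{-1}$ such that $(W,\omega_\phi)$ and $(W,\omega_{\phi^-})$ are $\mathbb Q$-Fano limits along $k_i$ and $k_i-1$ respectively. Moreover $\MA(\phi)=e^{-\phi^-}$, and $h_{k_i}\to\phi^--\phi$ uniformly.
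\end{prop}

\begin{proof}
By Lemma \ref{step}, the diameters of $\omega_{k_i-j}$ and the functions $h_{k_i-j}$ are bounded for each fixed $j\ge0$. Choose $l$ in Theorem \ref{LS} for a diameter bound valid for $j=0,1$, and identify $X$ with $X_i=\Phi_i(X)$. The curvature of $\chi_i=\frac1l\log\sum|s_a|^2$ is the restriction of a fixed multiple $\omega_{FS}$ of the Fubini-Study form. The functions $u_{i,j}=\phi_{k_i-j}-\chi_i$ satisfy $|u_{i,j}|\le C_j$ and
\begin{align}\label{local}
(\omega_{FS}+\ddbar u_{i,j})^n=Ve^{-u_{i,j+1}}e^{-\chi_i}.
\end{align}
Since $\Ric(\omega_{k_i-j})>0$, the Chern-Lu inequality and the maximum principle applied to $\log{\rm tr}_{\omega_{k_i-j}}\omega_{FS}-Au_{i,j}$, with $A$ large, give
\begin{align}\label{schwarz}
\omega_{FS}\le C_j\,\omega_{k_i-j}.
\end{align}

{\it The variety.} Near compact subsets of $W_{\reg}$, the submanifolds $X_i$ converge smoothly to $W$. We have $e^{-\chi_i}=|\Omega_i|_{FS}^{2/l}$, where $\Omega_i$ is the tautological trivialization of $K_{X_i}^l\otimes\mathcal O(1)$. By (\ref{local}) and (\ref{schwarz}), these volume forms have bounded mass and are at least $c\,\omega_{FS}^n$. So $\Omega_i$ subconverges to a nowhere vanishing section $\Omega$ on $W_{\reg}$ with $\int|\Omega|_{FS}^{2/l}<\infty$. As $W$ is normal, $K_W^{-l}\cong\mathcal O(1)$. The finiteness of the integral means that $W$ is klt \cite{BBEGZ}.

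{\it Smooth convergence.} On compact subsets of $W_{\reg}$, (\ref{local}) and (\ref{schwarz}) now show that $\omega_{k_i-j}$ is uniformly equivalent to $\omega_{FS}$ for each $j$. Hence each sequence $u_{i,j}$ is locally bounded in $C^{1,\beta}$. By (\ref{local}) and \cite{Wa}, each is locally bounded in $C^{2,\beta}$ for some $\beta>0$. By the Schauder estimates, a $C^{p,\beta}$ bound on $u_{i,j+1}$ gives a $C^{p+2,\beta}$ bound on $u_{i,j}$. Thus all $u_{i,j}$ subconverge smoothly on $W_{\reg}$. The limits for $j=0,1$ define $\phi,\phi^-$, and $\MA(\phi)=e^{-\phi^-}$.

{\it Continuity.} By (\ref{gradient}) and Theorem \ref{LS}, the functions $u_{i,0}=-\frac1l\log\sum|s_a|^2_{\phi_{k_i}}$ are uniformly Lipschitz for $\omega_{k_i}$. So they converge uniformly to a continuous function on $Z\cong W$. The $L^2$-norms of $\phi_{k_i}$ and $\phi_{k_i-1}$ are uniformly equivalent, so the two embeddings differ by a relatively compact sequence of invertible linear maps. The same argument therefore applies to $\phi^-$. Because the potentials are bounded, $\MA(\phi)$ and $\MA(\phi^-)$ have mass one on $W_{\reg}$. Thus no volume is lost in the limit. As $h_{k_i}$ is bounded, both metrics are normalized.

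{\it The distance.} We treat $\phi$; the argument for $\phi^-$ is the same. The inclusion $(W_{\reg},\omega_\phi)\to Z$ is a local isometry. Its complement has measure zero by volume convergence. Choose an $A\omega_{FS}$-plurisubharmonic function $v\le-1$ which is smooth on $W_{\reg}$ and tends to $-\infty$ at the singular set. Then $w=-\log(-v)$ satisfies
$$A\omega_{FS}+\ddbar w\ge\sqrt{-1}\partial w\wedge\bar\partial w.$$
Wedging with $\omega_\phi^{n-1}$ shows that $w$ has finite Dirichlet energy. Truncating $w$, we obtain compactly supported cut-off functions on $W_{\reg}$ which tend to $1$ and whose energies tend to $0$.

Let $F$ be the minimum of a constant and the intrinsic distance in $W_{\reg}$ from a point. The cut-off functions show that $F\in W^{1,2}(Z)$, with $|\nabla F|\le1$ almost everywhere. Ricci limit spaces have the Sobolev-to-Lipschitz property \cite{AGS}, so $F$ is $1$-Lipschitz for the distance of $Z$. Hence $Z$ is the completion of $(W_{\reg},\omega_\phi)$.
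\end{proof}

\subsection{KE and soliton limits}

A K-semistable Fano manifold has a unique K-polystable special degeneration \cite{LWX}. We denote it by $X_0$.

\begin{lem}\label{KE}
If the variety $W$ in Proposition \ref{limit} admits a KE metric, then $X$ is K-semistable and $W\cong X_0$.
\end{lem}

\begin{proof}
By \cite{Be}, $W$ is K-polystable. Its Hilbert point lies in the closure of the orbit of $[X]$. So $W$ is the special fiber of a flat family over a pointed smooth curve which is trivial, with fiber $X$, away from the marked point. Since $W$ is a normal irreducible fiber, the total space is normal, and $-l$ times its relative canonical divisor agrees with $\mathcal O(1)$ near $W$. K-semistability is open in such families \cite{BLX}, so $X$ is K-semistable. Two K-semistable fillings of a punctured family have the same K-polystable degeneration \cite{BX}. Comparing with the trivial family gives $W\cong X_0$.
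\end{proof}

Automorphisms of a $\mathbb Q$-Fano variety $W$ act on metrics by their canonical lifts. If $\xi$ is a real holomorphic vector field and $J\xi$ preserves $\phi$, put
$$\theta_\xi(\phi)=\frac{d}{dt}\Big|_{t=0}\exp(t\xi)^*\phi.$$
This is a bounded function with $\int\theta_\xi(\phi)e^{-\phi}=0$. Holomorphic vector fields on $W_{\reg}$ extend to $W$. Hence $\phi$ is a KR soliton exactly when $h_\phi-\theta_\xi(\phi)$ is constant for some such $\xi$. We need two facts from \cite{BW} (see also \cite{DaS}, and \cite{TZ} for the smooth case).
\begin{itemize}
\item[(a)] The integral $\int_We^{\theta_\xi(\phi)}\MA(\phi)$ does not depend on the $J\xi$-invariant continuous positively curved metric $\phi$.
\item[(b)] If $\phi,\psi$ are normalized solitons with the same vector field, then $\psi=\exp(\eta)^*\phi$ for a real holomorphic vector field $\eta$ such that $J\eta$ preserves $\phi$.
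\end{itemize}

\begin{prop}\label{rigid}
Let $\phi,\phi^-$ be continuous normalized metrics on $K_W^{-1}$ which are smooth and K\"ahler on $W_{\reg}$ and satisfy $\MA(\phi)=e^{-\phi^-}$. If both are KR solitons, then $\phi=\phi^-$ is KE.
\end{prop}

\begin{proof}
By the equation and the uniqueness of its bounded solution, an automorphism preserves $\phi$ if and only if it preserves $\phi^-$. These automorphisms form a compact group. Let $\mathfrak u$ be its Lie algebra and $\mathfrak z$ the center of $\mathfrak u$. The two soliton vector fields are determined by the metrics, so both lie in $J\mathfrak z$. The integral in (a) is a strictly convex function on $J\mathfrak z$. Each soliton vector field is a critical point of it, because $\int\theta_\zeta(\phi)e^{-\phi}=\int\theta_\zeta(\phi^-)e^{-\phi^-}=0$ for $\zeta\in J\mathfrak z$. So the two solitons have the same vector field $\xi$. By (b), $\phi^-=\exp(\eta)^*\phi$ with $\eta\in J\mathfrak u$. Thus
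\begin{align}\label{two}
\exp(\eta)^*\phi-\phi=h_\phi=\theta_\xi(\phi)+c,\qquad c=\int_Wh_\phi e^{h_\phi}\MA(\phi).
\end{align}
In particular $\theta_\xi(\phi)$ extends continuously to $W$. The identity
\begin{align}\label{flow}
\exp(\xi)^*\phi-\phi=\int_0^1\theta_\xi(\phi)\circ\exp(t\xi)\,dt
\end{align}
then holds on all of $W$.

Let $T$ be the compact torus generated by $J\xi$ and $J\eta$, and let $x\in W$ be a fixed point of $T$. For $\zeta\in J\,{\rm Lie}(T)$, the number $w_x(\zeta)=(\exp(\zeta)^*\phi-\phi)(x)$ is a fixed multiple of the weight of $\zeta$ on the fiber of $K_W^{-l}$ at $x$. Here $l$ is chosen so that $K_W^{-l}$ is very ample. By (\ref{two}) and (\ref{flow}),
$$w_x(\eta-\xi)=c\quad\text{for every fixed point }x.$$
The weights of $T$ on $H^0(W,K_W^{-l})$ lie in the convex hull of its weights on the fibers over fixed points. Hence $\eta-\xi$ acts on this space by a scalar, and so it is the zero vector field on $W$. Its canonical lift is then trivial, which gives $c=0$. But $c$ is the relative entropy of $e^{-\phi}$ with respect to $\MA(\phi)$. Therefore $h_\phi=0$.
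\end{proof}

\subsection{Proof of Theorem \ref{main}}

Part (1) follows from Corollary \ref{density}, Lemma \ref{step} and Proposition \ref{limit}.

\begin{proof}[Completion of proof of Theorem \ref{main}]
Suppose that $X$ is K-semistable. Then the Ding functional is bounded below \cite{Li}, so $\sum d_k<\infty$. Thus every sequence $k_i\to\infty$ is tame. Take a limit as in Proposition \ref{limit}. By (\ref{entropy}), $\int h_\phi\MA(\phi)=0$. Since $\int e^{h_\phi}\MA(\phi)=1$, we get $h_\phi=0$. So $\omega_\phi$ is KE, $h_{k_i}\to0$ uniformly, and $W\cong X_0$ by Lemma \ref{KE}. The KE metric on $X_0$ is unique up to automorphisms \cite{BBEGZ}. Hence the limit does not depend on the subsequence, which proves (2).

Suppose that $X$ is K-unstable. Apply Proposition \ref{limit} to a tame sequence. By Lemma \ref{KE}, $W$ has no KE metric. By Proposition \ref{rigid}, one of the limits $(W,\omega_\phi)$ and $(W,\omega_{\phi^-})$ is not a soliton. This proves (3).

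For the last assertion, we check that this limit cannot be isometric to another $\mathbb Q$-Fano limit which is a soliton. If it were, the two Ricci potentials would be bounded and would have the same Laplacian on the intersection of the regular parts. By the cut-off functions in the proof of Proposition \ref{limit}, their difference would have zero gradient. The Riemannian soliton equation would then hold for the Ricci potential on a dense open subset of $W_{\reg}$. Its Hessian would be $J$-invariant and its gradient holomorphic, a contradiction.
\end{proof}

\section{Invariant metrics on $\mathbf G$-spherical Fano manifolds}

\subsection{The affine function of a metric}

Let $X$ be $\mathbf G$-spherical, so that a Borel subgroup $\mathbf B$ has an open orbit. We refer to \cite{Tim} for the following facts. Each $R_m$ is multiplicity free,
$$R_m=\bigoplus_{\lambda\in\Delta_m}V_\lambda,$$
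where $V_\lambda$ is irreducible of highest weight $\lambda$. The closure $\Delta$ of $\bigcup_m\Delta_m/m$ is a convex polytope, the moment polytope. Let $r=\dim\Delta$, and let $\Psi$ be the set of positive roots whose coroots do not vanish identically on $\Delta$. Then $n=r+|\Psi|$.

We normalize the highest weight vectors $s_{m,\lambda}\in V_\lambda\subset R_m$ by their values at a point of the open $\mathbf B$-orbit, so that $s_{m,\lambda}s_{m',\lambda'}=s_{m+m',\lambda+\lambda'}$. For a metric $\phi$, the integral $\int\log|s_{m,\lambda}|^2_\phi\MA(\phi)$ is then additive in $(m,\lambda)$. So there is an {\it affine} function $a_\phi$ on $\Delta$ with
\begin{align}\label{affine}
\int_X\log|s_{m,\lambda}|_\phi^2\,\MA(\phi)=m\,a_\phi(\lambda/m).
\end{align}

Let $\mathcal H(M)$ be the set of $\mathbf K$-invariant normalized metrics $\phi$ with
$$\Ric(\omega_\phi)\ge0,\qquad\diam(X,\omega_\phi)\le M,\qquad|h_\phi|\le M.$$
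Constants $C_M$ depend only on $M$ and on $X$ with its group action. For $\phi\in\mathcal H(M)$, Jensen's inequality and Lemma \ref{basic}(3) give
\begin{align}\label{norms}
m\,a_\phi(\lambda/m)\le\log\|s_{m,\lambda}\|^2_{L^2}\le\log\sup|s_{m,\lambda}|^2_\phi\le m\,a_\phi(\lambda/m)+mC_M.
\end{align}

Let $l$ be given by Theorem \ref{LS} with $D=M$. On each $V_\lambda\subset R_l$, fix an orthonormal basis for the $\mathbf K$-invariant inner product in which $s_{l,\lambda}$ has length one. Let $b_\lambda=\sum|\sigma|^2$, summed over this basis. Together these bases define an embedding $\Phi_*$. The first assertion of the next lemma is the observation of Wang-Zhu \cite[Section 6]{WZ}.

\begin{lem}\label{torus}
For $\phi\in\mathcal H(M)$, the embedding in Theorem \ref{LS} can be chosen as $t\cdot\Phi_*$, where $t$ lies in the torus $\mathbb T=(\mathbb C^*)^{\Delta_l}$ of linear maps commuting with $\mathbf G$. Moreover,
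\begin{align}\label{bergman}
\Big|\phi-\frac1l\log\sum_{\lambda\in\Delta_l}e^{-l\,a_\phi(\lambda/l)}b_\lambda\Big|\le C_M.
\end{align}
\end{lem}

\begin{proof}
The $L^2$ inner product of $\phi$ is $\mathbf K$-invariant. By Schur's lemma the $V_\lambda$ are mutually orthogonal, and on $V_\lambda$ this inner product is $\|s_{l,\lambda}\|_{L^2}^2$ times the fixed one. So dividing the fixed basis of each $V_\lambda$ by $\|s_{l,\lambda}\|_{L^2}$ gives an orthonormal basis of $R_l$. Now (\ref{bergman}) follows from Theorem \ref{LS} and (\ref{norms}).
\end{proof}

\subsection{A Harnack inequality}

The slope of $a_\phi$ need not be bounded on $\mathcal H(M)$. However, the normalization of $\phi$ controls the value of $a_\phi$ at the point $\kappa=\sum_{\alpha\in\Psi}\alpha$.

\begin{lem}\label{pin}
The point $\kappa$ lies in the relative interior of $\Delta$, and $|a_\phi(\kappa)|\le C_M$ for all $\phi\in\mathcal H(M)$.
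\end{lem}

\begin{proof}
Choose $m$ and affinely independent $\lambda_0,\dots,\lambda_r\in\Delta_m$ with $\lambda_0/m$ in the relative interior of $\Delta$. Then $\langle\lambda_0,\alpha^\vee\rangle>0$ for $\alpha\in\Psi$. Choose $H_1,\dots,H_r$ in the Cartan subalgebra with $\det\big((\lambda_j-\lambda_0)(H_i)\big)\ne0$. Let $e_{\pm\alpha}$ be root vectors with $[e_\alpha,e_{-\alpha}]=\alpha^\vee$. Regarding elements of the Lie algebra as holomorphic vector fields, put
$$s=H_1\wedge\dots\wedge H_r\wedge\bigwedge_{\alpha\in\Psi}e_\alpha\in R_1.$$
This is the standard anticanonical section of a spherical variety (cf. \cite{GH}).

Consider the $n+1$ sections $\sigma_j=s_{m,\lambda_j}$, $0\le j\le r$, and $\sigma_\alpha=e_{-\alpha}\sigma_0$, $\alpha\in\Psi$. Their Wronskian
$$\mathcal W=\sigma_0^{n+1}\bigwedge_{j=1}^rd(\sigma_j/\sigma_0)\wedge\bigwedge_{\alpha\in\Psi}d(\sigma_\alpha/\sigma_0)$$
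is a holomorphic $n$-form with values in $K_X^{-(n+1)m}$. For $\alpha,\beta\in\Psi$ we have $e_\beta\sigma_j=0$ and $e_\alpha\sigma_\alpha=\langle\lambda_0,\alpha^\vee\rangle\sigma_0$. Also $e_\beta\sigma_\alpha=0$ if $\beta\ne\alpha$ and the height of $\beta$ is at least that of $\alpha$. So the determinant which computes $\mathcal W(s)$ is block triangular, and
\begin{align}\label{wronskian}
\mathcal W(s)=c\,\sigma_0^{n+1-r}\sigma_1\cdots\sigma_r,\qquad c\ne0.
\end{align}
Thus $s\neq0$ and its divisor is $\mathbf B$-stable. So $s$ is a $\mathbf B$-eigenvector, and it is a nonzero multiple of $s_{1,\kappa}$.

The section $s$ vanishes on every $\mathbf B$-stable prime divisor, since its $n$ factors are tangent to such a divisor. Hence $s^N/\sigma_0$ is holomorphic for large $N$, and $(N\kappa-\lambda_0)/(N-m)\in\Delta$. The point $\kappa$ is a strict convex combination of this point and $\lambda_0/m$. So it lies in the relative interior.

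Let $\phi\in\mathcal H(M)$. Since $|h_\phi|\le M$, the norm $|s|_\phi$ is comparable to the norm of $s$ in the K\"ahler metric. The sup norm is a $\mathbf K$-invariant norm on $V_{\lambda_0}$, and $e_{-\alpha}$ acts on $V_{\lambda_0}$ as a fixed linear combination of elements of $\mathbf K$. Therefore $\sup|\sigma_\alpha|_\phi\le C\sup|\sigma_0|_\phi$. Expanding $\mathcal W$ in covariant derivatives and using (\ref{gradient}), we get
$$|\mathcal W|\le C\,(\sup|\sigma_0|_\phi)^{n+1-r}\prod_{j=1}^r\sup|\sigma_j|_\phi.$$
By (\ref{wronskian}),
$$C_M|s|_\phi\ge\Big(\frac{|\sigma_0|_\phi}{\sup|\sigma_0|_\phi}\Big)^{n+1-r}\prod_{j=1}^r\frac{|\sigma_j|_\phi}{\sup|\sigma_j|_\phi}.$$
Take logarithms and integrate against $\MA(\phi)$. Then (\ref{affine}) and (\ref{norms}) give $a_\phi(\kappa)\ge-C_M$.

For the upper bound, let $J\xi\in{\rm Lie}(\mathbf K)$ and $\theta=\theta_\xi(\phi)$. The extreme values of $\theta$ are given by weights at zeros of $\xi$, so $\theta$ is bounded independently of $\phi$. Also $\theta$ is an eigenfunction with eigenvalue one of the weighted Laplacian of $e^{-\phi}$ \cite{Fu}. Hence
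$$\int_X|\bar\partial\theta|^2e^{-\phi}=\int_X\theta^2e^{-\phi}\le C.$$
It follows that $\int|Y|^2\MA(\phi)\le C_M$ for each factor $Y$ of $s$. The inequalities of Hadamard and Jensen now give $a_\phi(\kappa)\le C_M$.
\end{proof}

By Lemma \ref{pin} we can fix $\gamma>0$ such that
\begin{align}\label{gamma}
\kappa-\gamma^{-1}(p-\kappa)\in\Delta\quad\text{for all }p\in\Delta.
\end{align}
The essential point in the next proposition is that $\gamma$ does not depend on $M$.

\begin{prop}\label{harnack}
For all $\phi,\psi\in\mathcal H(M)$,
$$\sup(\psi-\phi)\le\gamma\sup(\phi-\psi)+C_M.$$
\end{prop}

\begin{proof}
Let $f=a_\psi-a_\phi$. By (\ref{bergman}), $\sup(\psi-\phi)\le\max_\Delta(-f)+C_M$. Since $f$ is affine, (\ref{gamma}) and Lemma \ref{pin} give
$$\max_\Delta(-f)\le\gamma\max_\Delta f-(\gamma+1)f(\kappa)\le\gamma\max_\Delta f+C_M.$$
Finally $|\sigma|^2_\psi\le e^{m\sup(\phi-\psi)}|\sigma|_\phi^2$ for $\sigma\in R_m$. By (\ref{norms}), $f\le\sup(\phi-\psi)+C_M$ at every point $\lambda/m$, and hence on $\Delta$.
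\end{proof}

\section{Proof of Theorem \ref{spherical}}

Let $\omega_0$ be $\mathbf K$-invariant. By uniqueness in Yau's theorem, all $\phi_k$ are $\mathbf K$-invariant.

\begin{prop}\label{uniform}
There is a constant $C$, independent of $\omega_0$, such that $d_k\le C$ for all large $k$.
\end{prop}

\begin{proof}
Let $B=\max\{B_0,B(\gamma)\}$, where $B_0$ comes from Proposition \ref{mean} and $B(\gamma)$ from (\ref{absorb}) and (\ref{gamma}). Put $L=4B+1$, and call $k\ge2$ {\it good} if $d_{k-1}+d_k\le L$. By Proposition \ref{mean} there are infinitely many good indices. By Lemma \ref{step} there is $M=M(n,L)$ such that $\phi_k\in\mathcal H(M)$ whenever $k$ is good.

Let $p<q$ be consecutive good indices. By Proposition \ref{harnack} and (\ref{potential}),
$$\sum_{k=p+1}^qd_k\le\sup(\phi_q-\phi_p)\le\gamma\sum_{k=p+1}^q\sup h_k+C_M.$$
Using (\ref{absorb}), we obtain
\begin{align}\label{excursion}
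\sum_{k=p+1}^qd_k\le2B(q-p)+2C_M.
\end{align}
No index strictly between $p$ and $q$ is good, so
$$L(q-p-1)\le\sum_{p<k<q}(d_{k-1}+d_k)\le L+4B(q-p)+4C_M.$$
Hence $q-p\le2L+4C_M$. Since all $d_k$ are nonnegative, (\ref{excursion}) bounds each $d_k$ with $p<k\le q$. This covers every $k$ beyond the first good index.
\end{proof}

\begin{proof}[Completion of proof of Theorem \ref{spherical}]
The estimate follows from Proposition \ref{uniform} and Lemma \ref{step}. Thus $\phi_k\in\mathcal H(M)$ for all large $k$, for some $M$ independent of $\omega_0$, and one integer $l$ serves for all initial metrics. Every sequence $k_i\to\infty$ is tame. By Proposition \ref{limit}, every Gromov-Hausdorff limit is a $\mathbb Q$-Fano limit $W$.

We identify $W$ as in \cite[Section 6]{WZ}. By Lemma \ref{torus}, its Hilbert point lies in the closure of $\mathbb T\cdot[\Phi_*(X)]$. The closure of a torus orbit in a projective space consists of finitely many orbits, one for each face of the weight polytope. Each of them contains the limit of the base point under a one-parameter subgroup. So only finitely many $W$ occur, and
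$$W\cong\lim_{z\to0}\tau(z)\cdot\Phi_*(X)$$
for some $\tau:\mathbb C^*\to\mathbb T$. As $\tau$ commutes with $\mathbf G$, it defines a $\mathbf G$-equivariant $\mathbb C^*$-degeneration with normal central fiber $W$. By \cite[Theorem B]{De}, such a degeneration is given by an element of the valuation cone, and its central fiber is $\mathbf G$-spherical.
\end{proof}

\section{Self-similar solutions on horospherical manifolds}

Let $X$ be horospherical, which means that a generic stabilizer contains a maximal unipotent subgroup. We take $\phi_*$ to be $\mathbf K$-invariant. In the ring $\bigoplus R_m$ we have $V_\lambda\cdot V_{\lambda'}=V_{\lambda+\lambda'}$ \cite{Tim}. So for each real linear function $\Lambda$ on the span of $\Delta-\kappa$, multiplying $V_\lambda\subset R_m$ by $e^{\Lambda(\lambda-m\kappa)/2}$ is an automorphism of this ring. It induces $g_\Lambda\in{\rm Aut}^0(X)$, which commutes with $\mathbf G$. This ring automorphism is the canonical action of $g_\Lambda$, because both fix the section $s$ of Lemma \ref{pin}. By (\ref{affine}),
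$$a_{g_\Lambda^*\phi}(p)=a_\phi(p)+\Lambda(p-\kappa).$$
Thus there is a unique $\Lambda$ for which $\hat\phi=g_\Lambda^*\phi$ has constant affine function. It depends continuously on $\phi$ in the $C^2$ topology.

\begin{proof}[Proof of Corollary \ref{selfsimilar}(1)]
Write $\hat\phi_k=g_k^*\phi_k$. For large $k$ we have $\hat\phi_k\in\mathcal H(M)$. So $|\hat\phi_k-\phi_*|\le C$ by Lemma \ref{pin} and (\ref{bergman}). By Theorem \ref{spherical} and (\ref{potential}), $|g_k^*\phi_{k-j}-\phi_*|\le C_j$ for each $j\ge0$ and all large $k$. We repeat the proofs of (\ref{schwarz}) and of the smooth estimates in Proposition \ref{limit}, now on $X$ and with $\omega_{\phi_*}$ in place of $\omega_{FS}$. They give $g_k^*\omega_k\ge c\,\omega_{\phi_*}$ and
\begin{align}\label{dissipative}
\limsup_{k\to\infty}\|\hat\phi_k-\phi_*\|_{C^p}\le C_p\quad\text{for all }p,
\end{align}
where $C_p$ does not depend on $\omega_0$.
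\end{proof}

\begin{proof}[Proof of Corollary \ref{selfsimilar}(2)]
We use the following fixed point theorem \cite{BL}, \cite[Section 2.6]{Ha}. Let $\mathcal T$ be a continuous self-map of a Banach space which sends bounded sets to relatively compact sets. If there is a bounded set in which every orbit eventually stays, then $\mathcal T$ has a fixed point.

For a $\mathbf K$-invariant function $f\in C^4(X)$, let $\psi$ be the normalized solution of
$$\MA(\psi)=\frac{e^{-\phi_*-f}}{\int_Xe^{-\phi_*-f}},$$
and put $\mathcal Tf=\hat\psi-\phi_*$. By Yau's estimates, $\mathcal T$ sends bounded subsets of $C^4(X)^{\mathbf K}$ to bounded subsets of $C^{5,\beta}(X)^{\mathbf K}$. By uniqueness of solutions it is continuous on $C^4(X)^{\mathbf K}$.

The iteration commutes with automorphisms. So $\mathcal T^kf=\hat\phi_k-\phi_*$, where $\phi_k$ is the iteration with $\phi_1=\psi$. These metrics are only known to be of class $C^{2k+3,\beta}$. However, they have positive Ricci curvature for $k\ge2$, so the inequalities of Lemma \ref{basic} and Section 4 extend to them by smooth invariant approximation. Hence (\ref{dissipative}) holds with $p=4$, and $\mathcal T$ has a fixed point.

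At the fixed point, $\MA(\psi)=e^{-g^*\psi}$ for some $g=g_\Lambda$. Elliptic regularity shows that $\psi$ is smooth, and $\omega_\psi$ solves (\ref{ss}). If a solution $\omega$ of (\ref{ss}) is a KR soliton, then so is $g^*\omega$, and $\omega$ is KE by Proposition \ref{rigid}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{selfsimilar}(3)]
Here $\mathbf G=GL_n(\mathbb C)$, and the $g_\Lambda$ are the dilations of $\mathbb C^n\setminus\{0\}$. Put $x=\log|z|^2$. An invariant metric $\phi$ is determined by the push-forward $e^{-u(x)}dx$ of the measure $e^{-\phi}$. We have $\omega_\phi=\ddbar(u+nx)$. The derivative $u'$ is an increasing diffeomorphism $\mathbb R\to(-1,1)$, and $e^{|x|}(1\mp u')$ has a positive limit as $x\to\pm\infty$. One step $u\mapsto u_+$ of the iteration is given by
\begin{align}\label{ode}
P(u_+'(x))=\int_{-\infty}^xe^{-u},\qquad P(y)=\frac{(n+y)^n-(n-1)^n}{(n+1)^n-(n-1)^n}.
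\end{align}

Let $v$ correspond to the solution found in part (2), so that $v_+$ is a translate of $v$. Define $\delta$ by $u'(x)=v'(x+\delta(x))$, and define $\delta_+$ in the same way from $u_+$ and $v_+$. These functions extend continuously to $[-\infty,\infty]$. The oscillation $o(u)=\max\delta-\min\delta$ is continuous on smooth K\"ahler metrics. It does not change when $u$ or $v$ is translated.

We claim that $o(u_+)<o(u)$ if $o(u)>0$. Translate $v$ so that $\max\delta=0$. Then $u'\le v'$ and $u'\not\equiv v'$. So the ratio $\rho=e^{-u}/e^{-v}$ of two probability densities is nondecreasing and nonconstant. Hence $\rho(-\infty)<1<\rho(+\infty)$, and $\int_{-\infty}^xe^{-u}<\int_{-\infty}^xe^{-v}$ for all $x$. By (\ref{ode}), $\delta_+<0$ on $\mathbb R$, and
$$\delta_+(-\infty)=\log\rho(-\infty)<0,\qquad\delta_+(+\infty)=-\log\rho(+\infty)<0.$$
Thus $\max\delta_+<\max\delta$. In the same way $\min\delta_+>\min\delta$, which proves the claim.

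It follows that $o(u_k)$ is nonincreasing along the iteration. By part (1), $\{\hat\phi_k\}$ is relatively compact. Any limit point $u$ satisfies $o(u_+)=o(u)=\lim o(u_k)$. So $o(u)=0$, and $u$ is a translate of $v$. Only one translate of $v$ has constant affine function. Therefore $\hat\phi_k$ converges smoothly to this translate.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} Ambrosio, L., Gigli, N. and Savar\'e, G., \textit{Metric measure spaces with Riemannian Ricci curvature bounded from below}, Duke Math. J., \textbf{163} (2014).

\bibitem{Bam} Bamler, R., \textit{Convergence of Ricci flows with bounded scalar curvature}, Ann. of Math., \textbf{188} (2018).

\bibitem{BM} Bando, S. and Mabuchi, T., \textit{Uniqueness of Einstein K\"ahler metrics modulo connected group actions}, Adv. Stud. Pure Math., \textbf{10} (1987).

\bibitem{Be} Berman, R., \textit{K-polystability of $\mathbb Q$-Fano varieties admitting K\"ahler-Einstein metrics}, Invent. Math., \textbf{203} (2016).

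\bibitem{BBEGZ} Berman, R., Boucksom, S., Eyssidieux, P., Guedj, V. and Zeriahi, A., \textit{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math., \textbf{751} (2019).

\bibitem{BW} Berman, R. and Witt Nystr\"om, D., \textit{Complex optimal transport and the pluripotential theory of K\"ahler-Ricci solitons}, arXiv:1401.8264.

\bibitem{BL} Billotti, J. and LaSalle, J., \textit{Dissipative periodic processes}, Bull. Amer. Math. Soc., \textbf{77} (1971).

\bibitem{BLX} Blum, H., Liu, Y. and Xu, C., \textit{Openness of K-semistability for Fano varieties}, Duke Math. J., \textbf{171} (2022).

\bibitem{BX} Blum, H. and Xu, C., \textit{Uniqueness of K-polystable degenerations of Fano varieties}, Ann. of Math., \textbf{190} (2019).

\bibitem{CSW} Chen, X.X., Sun, S. and Wang, B., \textit{K\"ahler-Ricci flow, K\"ahler-Einstein metric, and K-stability}, Geom. Topol., \textbf{22} (2018).

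\bibitem{CW} Chen, X.X. and Wang, B., \textit{Space of Ricci flows (II), Part B: Weak compactness of the flows}, J. Differential Geom., \textbf{116} (2020).

\bibitem{asym} \textit{Complete asymptotics of the K\"ahler-Ricci flow on K-semistable Fano manifolds}, arXiv:2612.13494.

\bibitem{DR} Darvas, T. and Rubinstein, Y., \textit{Convergence of the K\"ahler-Ricci iteration}, Anal. PDE, \textbf{12} (2019).

\bibitem{DaS} Datar, V. and Sz\'ekelyhidi, G., \textit{K\"ahler-Einstein metrics along the smooth continuity method}, Geom. Funct. Anal., \textbf{26} (2016).

\bibitem{De} Delcroix, T., \textit{K-stability of Fano spherical varieties}, Ann. Sci. \'Ec. Norm. Sup\'er., \textbf{53} (2020).

\bibitem{DS} Donaldson, S. and Sun, S., \textit{Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math., \textbf{213} (2014).

\bibitem{Fu} Futaki, A., \textit{K\"ahler-Einstein metrics and integral invariants}, Lecture Notes in Math. \textbf{1314}, Springer, 1988.

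\bibitem{GH} Gagliardi, G. and Hofscheier, J., \textit{Gorenstein spherical Fano varieties}, Geom. Dedicata, \textbf{178} (2015).

\bibitem{GM} Gromov, M. and Milman, V., \textit{A topological application of the isoperimetric inequality}, Amer. J. Math., \textbf{105} (1983).

\bibitem{Ha} Hale, J., \textit{Asymptotic behavior of dissipative systems}, Amer. Math. Soc., 1988.

\bibitem{Har} Hartshorne, R., \textit{Algebraic geometry}, Springer, 1977.

\bibitem{Ke} Keller, J., \textit{Ricci iterations on K\"ahler classes}, J. Inst. Math. Jussieu, \textbf{8} (2009).

\bibitem{Li} Li, C., \textit{Yau-Tian-Donaldson correspondence for K-semistable Fano manifolds}, J. Reine Angew. Math., \textbf{733} (2017).

\bibitem{LWX} Li, C., Wang, X. and Xu, C., \textit{Algebraicity of the metric tangent cones and equivariant K-stability}, J. Amer. Math. Soc., \textbf{34} (2021).

\bibitem{LY} Li, P. and Yau, S.-T., \textit{On the parabolic kernel of the Schr\"odinger operator}, Acta Math., \textbf{156} (1986).

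\bibitem{LS} Liu, G. and Sz\'ekelyhidi, G., \textit{Gromov-Hausdorff limits of K\"ahler manifolds with Ricci curvature bounded below}, Geom. Funct. Anal., \textbf{32} (2022).

\bibitem{Na} Nadel, A., \textit{On the absence of periodic points for the Ricci curvature operator acting on the space of K\"ahler metrics}, in Modern methods in complex analysis, Princeton Univ. Press, 1995.

\bibitem{Ru} Rubinstein, Y., \textit{Some discretizations of geometric evolution equations and the Ricci iteration on the space of K\"ahler metrics}, Adv. Math., \textbf{218} (2008).

\bibitem{ST} Sesum, N. and Tian, G., \textit{Bounding scalar curvature and diameter along the K\"ahler Ricci flow (after Perelman)}, J. Inst. Math. Jussieu, \textbf{7} (2008).

\bibitem{Ti87} Tian, G., \textit{On K\"ahler-Einstein metrics on certain K\"ahler manifolds with $C_1(M)>0$}, Invent. Math., \textbf{89} (1987).

\bibitem{Ti97} Tian, G., \textit{K\"ahler-Einstein metrics with positive scalar curvature}, Invent. Math., \textbf{130} (1997).

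\bibitem{TZh} Tian, G. and Zhang, Z.L., \textit{Regularity of K\"ahler-Ricci flows on Fano manifolds}, Acta Math., \textbf{216} (2016).

\bibitem{TZ} Tian, G. and Zhu, X.H., \textit{A new holomorphic invariant and uniqueness of K\"ahler-Ricci solitons}, Comment. Math. Helv., \textbf{77} (2002).

\bibitem{Tim} Timashev, D., \textit{Homogeneous spaces and equivariant embeddings}, Springer, 2011.

\bibitem{WZ} Wang, F. and Zhu, X.H., \textit{K\"ahler-Ricci flow on $\mathbf G$-spherical Fano manifolds}, arXiv preprint, May 2023.

\bibitem{WaZ} Wang, X.-J. and Zhu, X.H., \textit{K\"ahler-Ricci solitons on toric manifolds with positive first Chern class}, Adv. Math., \textbf{188} (2004).

\bibitem{Wa} Wang, Y., \textit{On the $C^{2,\alpha}$ regularity of the complex Monge-Amp\`ere equations}, Math. Res. Lett., \textbf{19} (2012).

\bibitem{Ya} Yau, S.-T., \textit{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math., \textbf{31} (1978).

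\bibitem{Zh} Zhang, K., \textit{The Ricci iteration towards cscK metrics}, arXiv:2311.15524.

\end{thebibliography}
\end{document}
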